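\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{MD}_{g,n}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dens}{\mathrm{dens}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{question}{Question}

\title[The generic affine interval exchange]{Teichm\"uller recurrence, dilation surfaces and the generic affine interval exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ghazouani's conjecture that almost every affine interval exchange transformation on at least three intervals is Morse-Smale, and that so is the vertical foliation of almost every dilation surface. The statement for surfaces holds for each fixed non-trivial linear holonomy. We also show that for every piecewise affine circle homeomorphism $f$ other than a rotation, $f+t$ is Morse-Smale for almost every $t$. The main step is a recurrence theorem for the Teichm\"uller flow which holds on every dilation surface.
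\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the dynamics of a piecewise affine bijection of the interval or of the circle whose parameters are chosen at random.

From the topological point of view the typical behaviour is known: it is \emph{Morse-Smale}, meaning that all orbits are governed by finitely many attracting and repelling cycles (Liousse \cite{Liousse}). This says little about Lebesgue measure. For instance, Herman \cite{Herman} showed that in a smooth family of smooth circle diffeomorphisms with non-constant rotation number, minimal maps occupy a set of parameters of positive measure. Ghazouani found that the simplest piecewise affine maps behave differently.

\begin{theorem*}[Ghazouani, \cite{Ghazouani}]
Among piecewise affine circle homeomorphisms with two break points, the Morse-Smale ones have full Lebesgue measure.
\end{theorem*}

\noindent He conjectured \cite[Section 8]{Ghazouani} that the same holds for any number of break points, and more generally for affine interval exchange transformations. We prove this conjecture.

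\begin{theorem}\label{aiet}
For every $d\geq 3$ and every permutation of $d$ letters, almost every affine interval exchange transformation with this permutation is Morse-Smale.
\end{theorem}

\noindent On the circle a single random parameter is enough.

\begin{theorem}\label{circle}
Let $f$ be an orientation-preserving piecewise affine homeomorphism of $\R/\Z$ which is not a rotation. Then $x\mapsto f(x)+t$ is Morse-Smale for almost every $t$.
\end{theorem}

\noindent Comparable results on the measure of rational rotation numbers exist for non-affine circle maps with breaks \cite{KhaninVul,Khmelev}.

\vspace{2mm}

As in \cite{Ghazouani}, we obtain these theorems from the geometry of \emph{dilation surfaces}, which are made of polygons glued along parallel sides by maps $z\mapsto az+b$ with $a>0$. A dilation surface is \emph{strict} if it is not a translation surface. Let $\M$ be the moduli space of triangulable dilation surfaces of genus $g$ with $n$ marked points. The next statement contains the other half of Ghazouani's conjecture, the case $(g,n)=(1,2)$ being the main result of \cite{Ghazouani}.

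\begin{theorem}\label{surfaces}
In every isoholonomic leaf of $\M$ with non-trivial linear holonomy, almost every surface has a Morse-Smale vertical foliation. The same holds for almost every surface in $\M$ if $(g,n)\neq(1,1)$.
\end{theorem}

\noindent The space $\mathcal{MD}_{1,1}$ has to be excluded because it consists of translation tori.

It is also asked in \cite{Ghazouani} whether almost every direction is Morse-Smale on \emph{each} strict surface. This is known in special cases, such as the Disco surface \cite{BFG} and one-holed tori \cite{HaberleWang}. Tahar \cite{Tahar} obtained an open dense set of Morse-Smale directions on surfaces with a horizon saddle connection, that is, one which each leaf crosses a bounded number of times. For arbitrary surfaces, Boulanger, Ghazouani and Tahar \cite{BGT} proved that directions with a closed leaf are dense. We prove the following.

\begin{theorem}\label{each}
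Let $\Sigma$ be a dilation surface, not necessarily triangulable.
\begin{enumerate}
\item Almost every directional foliation of $\Sigma$ is Morse-Smale or minimal.
\item If $\Sigma$ is strict and its Morse-Smale directions do not have full measure, then the closure of its $\mathrm{SL}(2,\R)$-orbit contains a strict surface with no hyperbolic closed geodesic.
\item If $\Sigma$ is a strict torus, with any number of singularities, then almost every direction is Morse-Smale.
\end{enumerate}
\end{theorem}

\noindent By (1), invariant sets which are transversally Cantor sets occur for a null set of directions on every surface, and the Morse-Smale directions of Tahar's surfaces have full measure. Part (2) reduces the question about individual surfaces to the conjecture \cite{DFG,BGT} that every strict surface has one hyperbolic closed geodesic. We prove that conjecture only in genus one.

\vspace{3mm}

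\paragraph*{\bf Outline of the article}
Section \ref{dilation} contains background. In Section \ref{veering} we renormalise a direction by flipping the edges of a veering triangulation. If the flips come to an end, the direction is Morse-Smale.

Section \ref{dynamics} is the heart of the article. We show that for almost every other direction the Teichm\"uller ray returns to a compact set. For translation surfaces this is due to Kerckhoff, Masur and Smillie \cite{KMS}, whose argument relies on length and area. Neither is available here, and we work with the lifetimes of edges instead. We then show that the linear holonomy does not vanish in the limit.

In Section \ref{main} we prove that at each return a definite proportion of the parameters becomes Morse-Smale, and deduce Theorem \ref{surfaces}. No invariant measure on moduli space is needed (see \cite{Ghazouani,ApisaSalter} for such measures). Section \ref{exchanges} deals with interval exchanges and Section \ref{tori} with tori.

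\section{Dilation surfaces}\label{dilation}

\begin{defi}
A dilation surface is a closed connected surface $\Sigma$ with a finite set $V$ of marked points and an atlas on $\Sigma\setminus V$ whose transition maps have the form $z\mapsto az+b$, $a>0$. Each marked point has a neighbourhood modelled on a Euclidean cone of angle $2k\pi$, $k\geq1$, cut along a ray and reglued by a dilation.
\end{defi}

\noindent Regular points may be marked. The factors $a$ define the \emph{linear holonomy} $\rho\in H^1(\Sigma\setminus V,\R_+^*)$, and $\Sigma$ is strict when $\rho$ is non-trivial.

\subsection{Directional foliations}
We write $z=X+iY$. By \emph{direction $t$} we mean the direction of the vector $(t,1)$, so $t=0$ is vertical. A \emph{saddle connection} is a leaf with both ends in $V$. A \emph{closed geodesic} is a closed leaf avoiding $V$. It is \emph{flat} if its holonomy is $1$, and \emph{hyperbolic} otherwise. A hyperbolic closed geodesic persists under small changes of the direction and of the surface.

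Consider a direction with no saddle connection. It is \emph{minimal} if every half-leaf not ending in $V$ is dense. It is \emph{Morse-Smale} if there are finitely many closed leaves, all hyperbolic, and every such half-leaf lies on one of them or spirals towards one. Both properties survive when regular marked points are forgotten. We will use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{BGT}}]\label{bgt}
On every dilation surface the directions of closed geodesics are dense.
\end{theorem}

For $y>0$, let $\Sigma_{t,y}$ be the surface obtained by composing the charts with
$$(X,Y)\longmapsto (X-tY,\ yY).$$
Scalar matrices act trivially, so $s\mapsto\Sigma_{t,e^{-s}}$ is the Teichm\"uller ray associated with the direction $t$.

\subsection{Triangulations and moduli spaces}
Our triangulations have vertex set $V$ and saddle connections as edges. We denote by $E=6g-6+3n$ and $F$ the numbers of edges and triangles. The directions of the edges are local coordinates on $\M$. They define its topology and its Lebesgue measure class.

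\begin{lemma}\label{complete}
Suppose that a half-leaf crosses infinitely many triangles whose diameters, in a chart continued along the leaf, are bounded below. Then it has infinite length in this chart.
\end{lemma}

\begin{proof}
A segment is seen from a vertex under an angle less than $\pi$, so the leaf crosses a bounded number of consecutive edges around any one vertex. Whenever it passes from turning around one vertex to turning around another, it joins opposite sides of a quadrilateral made of two adjacent triangles. Up to dilation there are finitely many such quadrilaterals, so this takes a length bounded below.
\end{proof}

\subsection{Horizontal deformations}\label{deformations}
Fix a chart on each triangle. A \emph{cocycle} assigns a real number to each oriented side of each triangle. The number changes sign with the orientation, the sum around each triangle is zero, and the two numbers on an edge differ by the gluing factor of that edge. The space $Z$ of cocycles is the twisted cohomology group $H^1(\Sigma,V;\R_\rho)$, and does not depend on the triangulation.

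A linear relation between the $F$ triangle equations would trivialise $\rho$. So if $\Sigma$ is strict, $Z$ has dimension $E-F$ and depends smoothly on the gluing factors.

The components of the edge vectors form two cocycles, again denoted by $X$ and $Y$. The pairs $(X',Y')\in Z^2$ close to $(X,Y)$, taken up to scale, parametrise the nearby surfaces with the same holonomy, that is, the \emph{isoholonomic leaf}. We call the surfaces $(X',Y)$ \emph{horizontal deformations} of $\Sigma$.

\begin{theorem}\label{horizontal}
Almost every small horizontal deformation of a strict triangulated dilation surface has a Morse-Smale vertical foliation.
\end{theorem}

\noindent Theorem \ref{surfaces} follows from this by Fubini's theorem. Indeed translation surfaces form a locus of dimension $4g+2n-3$, which is less than $E$ unless $(g,n)=(1,1)$.

Marking more regular points replaces $Z$ by a space which maps linearly onto $Z$, and whose extra coordinates move the new points horizontally. We may therefore add marked points when proving Theorem \ref{horizontal}.

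\section{Veering triangulations}\label{veering}

Fix a direction $t$. We call $x=X-tY$ the \emph{abscissa} and $Y$ the \emph{ordinate}. The \emph{width} and \emph{height} of a figure are the lengths of its ranges of abscissae and ordinates. They are always compared in a common chart. A non-horizontal saddle connection $\sigma$ has a direction $t_\sigma$, a height $h_\sigma$ and a width $w_\sigma$, and the ratio
$$r_\sigma=w_\sigma/h_\sigma=|t-t_\sigma|$$
does not depend on the chart.

\begin{defi}
A triangle is veering if its vertices have distinct abscissae and distinct ordinates, and its middle vertex (the one of intermediate abscissa) is the lowest or the highest. It is a merge in the first case and a split in the second. A triangulation is veering if all its triangles are.
\end{defi}

\noindent The side opposite the middle vertex is called \emph{wide} and the other two \emph{narrow}. A veering triangulation remains veering as $t$ varies in a bounded open interval $I$, whose ends are directions of edges. For (half-)translation surfaces these triangulations and their flips are well known \cite{Agol,Gueritaud,BDGGS}.

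\begin{lemma}\label{existence}
After adding finitely many marked points, every dilation surface has a triangulation which is veering for $t=0$.
\end{lemma}

\begin{proof}
Call \emph{square} an affine immersion into $\Sigma\setminus V$ of an open square with sides parallel to the axes. By compactness, we can add marked points so densely that each square, together with all the squares meeting it, lies in one disc or cone chart containing at most one of the original marked points. Choose the new points generically. Then none of them is the end of a horizontal or vertical saddle connection, and no square has four marked points on its boundary.

The triangles with marked vertices inscribed in squares now form the $L^\infty$-Delaunay triangulation. The proof is that of \cite[Proposition 2.1]{Gueritaud}, whose two steps take place in a single chart. First, for two overlapping squares, a line separates the convex hulls of the marked points on their boundaries, so the triangles have disjoint interiors. Second, sliding a square through the ends of an edge until it meets a third point gives a triangle on each side of that edge, so the triangles cover $\Sigma$.

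The vertices of an inscribed triangle lie on different sides of the square. The middle one is thus on the top or the bottom side, and the triangle is veering.
\end{proof}

\begin{lemma}\label{box}
Let $\Delta$ be a triangle of a veering triangulation. A horizontal ray issued from a point of $\Delta\setminus V$ can be continued, without meeting $V$, as long as its abscissa lies strictly between the extreme abscissae of $\Delta$.
\end{lemma}

\begin{proof}
Say that the ray goes to the right. It leaves a veering triangle only through a side containing the rightmost vertex, and this is the only vertex it can hit. So the largest abscissae of the successive triangles it crosses are non-decreasing, and it cannot meet $V$ too early. If it ceased to exist too early, it would cross infinitely many triangles of width bounded below within a finite length. This contradicts Lemma \ref{complete}.
\end{proof}

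\subsection{Counting saddle connections}
We say that a non-horizontal saddle connection $\sigma$ is \emph{$\delta$-free on the right} if the horizontal rays issued to the right from its interior points all travel a length $\delta h_\sigma$ before possibly meeting $V$, and at least one of them does eventually meet $V$. Freeness on the left is defined likewise, and \emph{$\delta$-free} means $\delta$-free on at least one side. This notion does not involve $t$. Let $2\pi m$ be the sum of the cone angles at the marked points.

\begin{lemma}\label{count}
At most $2m^2(2\ell/\delta+1)$ saddle connections are $\delta$-free and have their direction in a given interval of length $\ell$.
\end{lemma}

\begin{proof}
The horizontal separatrices cut the neighbourhoods of the marked points into $m$ upper and $m$ lower half-discs. It is enough to exclude two saddle connections $\sigma_1,\sigma_2$ which start in the same upper half-disc, end in the same lower half-disc, are $\delta$-free on the same side (say the right), and satisfy $0<t_{\sigma_2}-t_{\sigma_1}<\delta$.

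In the chart at their common lower end, $\sigma_2$ runs inside the free region of $\sigma_1$ up to the height of $\sigma_1$, so it cannot end below that height. Hence every ray going right from the interior of $\sigma_1$ reaches the interior of $\sigma_2$ before meeting $V$. In the chart at their common upper end, $\sigma_1$ runs inside the free region of $\sigma_2$. Hence every ray going right from the interior of $\sigma_2$ reaches the interior of $\sigma_1$ before meeting $V$. These rays therefore cross $\sigma_1$ and $\sigma_2$ alternately for ever. None of them meets $V$, which contradicts the definition.
\end{proof}

\subsection{Flips}
An edge $e$ is \emph{large} if it is the wide side of both its triangles. These form a quadrilateral with vertices $A,B$ (the left and right ends of $e$), $U$ (the highest) and $D$ (the lowest), which is convex. To \emph{flip} $e$ is to replace it by $\sigma=DU$. We only do so when $t_\sigma\neq t$. The two new triangles are then veering and narrower than $e$.

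Distinct large edges share no triangle, so their flips commute. We say that $t$ is \emph{terminating} if some sequence of flips leads to a triangulation with no large edge. By commutation, all maximal sequences of flips then lead to this same triangulation.

The \emph{type} of a veering triangulation is its combinatorics together with the left-to-right orientation of the edges. Its \emph{track} is the type together with the vector in $(0,1)^F$ giving the relative abscissa of each middle vertex in its triangle. The track determines the holonomy, the possible flips and the tracks after these flips. Being terminating is an open condition on the track.

\begin{lemma}\label{terminating}
A terminating direction is Morse-Smale.
\end{lemma}

\begin{proof}
Suppose that there is no large edge. An upward leaf leaves a merge through its wide side. This edge is narrow in the next triangle, which is therefore a merge. So each merge has a well-defined successor, and a leaf which enters a merge ends up in a cycle of merges. Upward separatrices start in merges, and upward leaves can only end in splits. Hence there is no saddle connection.

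The return map along a cycle of merges sends an edge affinely onto a proper subinterval of itself. Its fixed point is not an end of the edge, for otherwise the cycle would turn around a vertex without meeting the direction $t$. So each cycle of merges carries an attracting closed leaf, which attracts all leaves entering the cycle.

Symmetrically, each split has a well-defined predecessor. An upward leaf which stays in splits for ever thus runs in a cycle of splits, and is the repelling closed leaf of that cycle. Downward leaves are treated in the same way.
\end{proof}

\subsection{The life of an edge}
Assume now that $t$ is not the direction of a saddle connection. The \emph{time} of the flip from $e$ to $\sigma$ is $\log(h_\sigma/w_e)$. It is greater than $\log(\text{height}/\text{width})$ for the two old triangles, and smaller than this quantity for the two new ones. We always perform the earliest available flip, so that the times are non-decreasing.

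Let $b_\sigma$ and $d_\sigma\leq\infty$ be the times at which the edge $\sigma$ is born and dies, with $b_\sigma=-\infty$ for the initial edges. We have
$$e^{-d_\sigma}<r_\sigma<e^{-b_\sigma},$$
so no saddle connection is born twice. If $\sigma$ is born from $e$, put
$$a_\sigma=\log(w_e/w_\sigma)=-b_\sigma-\log r_\sigma .$$
Since flips decrease the widths of triangles, every triangle having $\sigma$ as a side has a width $W$ satisfying
\begin{equation}\label{ratio}
w_\sigma\leq W\leq e^{a_\sigma}w_\sigma .
\end{equation}
For an initial edge, we let $a_\sigma$ be the least number for which \eqref{ratio} holds.

By Lemma \ref{box}, horizontal rays from $\sigma$ avoid $V$ until they reach the abscissa of $A$ or $B$. Two of them end at $A$ and $B$. Therefore
\begin{equation}\label{free}
\text{$\sigma$ is $\delta$-free with}\quad \delta=\frac{w_e-w_\sigma}{2h_\sigma}=\frac{e^{-b_\sigma}-r_\sigma}{2}.
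\end{equation}

\begin{lemma}
Only finitely many flips occur before any given time $s$.
\end{lemma}

\begin{proof}
The edges born before $s$ have directions in a bounded interval. Those with $a_\sigma\geq\log2$ are $\frac14e^{-s}$-free, so they are finitely many by Lemma \ref{count}. By \eqref{ratio}, there is $\kappa>0$ such that, before time $s$, each side of each triangle has at least $\kappa$ times the width of that triangle. In a flip, $w_e-w_\sigma$ is the sum of the widths of two sides of the quadrilateral. So all the edges born before $s$ are $\kappa e^{-s}$-free, and Lemma \ref{count} applies again.
\end{proof}

\noindent We denote by $T(s)$ the triangulation obtained after all the flips of time at most $s$.

\section{Dynamics of the Teichm\"uller flow}\label{dynamics}

In this section $\Sigma$ has a triangulation $T_0$ which is veering for $t\in I$.

\begin{defi}\label{defrec}
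A direction $t\in I$ without saddle connection is recurrent if there are constants $K,L$ and arbitrarily large $s$ such that
\begin{itemize}
\item every edge of $T(s)$ dies by time $s+L$;
\item every edge alive at some time in $[s,s+L]$ has $a_\sigma\leq K$ and $|s+\log r_\sigma|\leq K$.
\end{itemize}
\end{defi}

\noindent At such times $s$ the triangles of $T(s)$, seen in $\Sigma_{t,e^{-s}}$, lie in a compact set of veering shapes. So along a subsequence these triangulated surfaces converge to a surface with a veering triangulation. We call it a \emph{limit surface} of $t$.

\begin{proposition}\label{recurrence}
Almost every $t\in I$ is terminating or recurrent.
\end{proposition}

The idea is as follows. An edge is rarely much narrower than its triangles when it is born, and by \eqref{ratio} these triangles cannot shrink much during its life. So they seldom change while the edge lives for a long time. Long lives thus spread from edge to edge across the whole surface. But it is rare for all edges to live long while a large edge exists.

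\subsection{Proof of recurrence}
Fix a compact interval $J\subset I$. Let $N$ be the set of non-terminating $t\in J$ which are not directions of saddle connections. After rescaling $Y$, we may assume that for $t\in J$ all flips occur at positive times. Take $\varepsilon_0\leq\frac12$ smaller than $r_\sigma$ for all initial edges and all $t\in J$. Below, $C$ denotes constants depending only on $T_0$ and $J$. For $t\in N$ and $s\geq0$ put
$$n_\varepsilon(t,s)=\#\{\sigma \mid b_\sigma\leq s,\ r_\sigma\leq\varepsilon e^{-s}\}.$$

\begin{lemma}\label{steep}
For $\varepsilon\leq\varepsilon_0$ and $s\geq0$ we have $\int_N n_\varepsilon(t,s)\,dt\leq C\varepsilon$.
\end{lemma}

\begin{proof}
By \eqref{free}, an edge which is counted for some $t$ is $\frac14e^{-s}$-free, and its direction is within distance $1$ of $J$. By Lemma \ref{count} there are at most $Ce^s$ such saddle connections. Each is counted for a set of $t$ of measure at most $2\varepsilon e^{-s}$.
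\end{proof}

For $\mathcal S\subset N\times[0,\infty)$, set
$$\dens(\mathcal S)=\limsup_{S\to\infty}\frac1S\,\Leb\big(\mathcal S\cap(N\times[0,S])\big).$$

\begin{lemma}\label{onedies}
Let $\mathcal P_L$ be the set of $(t,s)$ such that no edge of $T(s)$ dies by time $s+L$. Then $\dens(\mathcal P_L)\to0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Since $t\in N$, the triangulation $T(s)$ has a large edge $e$. If $(t,s)\in\mathcal P_L$, the diagonal $DU$ of its quadrilateral has height greater than $e^{s+L}w_e$. One of the sides $DA$, $AU$ has at least half this height, and its width is less than $w_e$. So $n_{2e^{-L}}(t,s)\geq1$, and Lemma \ref{steep} applies.
\end{proof}

\begin{lemma}\label{spread}
For $L'>L\geq1$, let $\mathcal Q_{L,L'}$ be the set of $(t,s)$ such that some triangle of $T(s)$ has a side dying by time $s+L$ and a side $\sigma$ with $d_\sigma>s+L'$. For fixed $L$, $\dens(\mathcal Q_{L,L'})\to0$ as $L'\to\infty$.
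\end{lemma}

\begin{proof}
Let $\varepsilon\leq\varepsilon_0e^{-L}$. Call a flip of time $s'$ \emph{good} if the four sides of its quadrilateral have $r>\varepsilon e^{-s'}$. If $n_{\varepsilon e^L}(t,s+L)=0$, all flips with time in $(s,s+L]$ are good. By Lemma \ref{steep}, this condition fails on a set of density at most $C\varepsilon e^L$.

\vspace{1mm}
\emph{One edge.} Fix $t$, an edge $\sigma$ and one of its two sides. Let $\Delta_0,\Delta_1,\dots$ be the successive triangles on that side during the life of $\sigma$. Let $W_k$ and $H_k$ be their widths and heights in a chart of $\sigma$. The flip creating $\Delta_k$, $k\geq 1$, has time $s_k=\log(H_k/W_{k-1})$. Put $u_k=\log(W_{k-1}/W_k)>0$. By \eqref{ratio} we have $\sum u_k\leq a_\sigma$, and for $k\geq2$
\begin{equation}\label{gap}
s_k-s_{k-1}=\log(H_k/H_{k-1})+u_{k-1}.
\end{equation}

If $\sigma$ is wide in $\Delta_k$, then $\Delta_k$ is the last triangle of the list. Otherwise, let $\sigma'$ be the side opposite $\sigma$ in the quadrilateral of the $k$-th flip. Up to symmetry $\sigma=AD$, $\sigma'=UB$, $\Delta_{k-1}=ADB$, $\Delta_k=ADU$, and $D$ is to the left of $U$. Thus
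$$W_{k-1}-W_k=w_{\sigma'}\qquad\text{and}\qquad H_k-H_{k-1}\leq h_{\sigma'}.$$
If the flip is good, then $w_{\sigma'}>\varepsilon h_{\sigma'}W_{k-1}/H_k$, and so
$$u_k\geq1-\frac{W_k}{W_{k-1}}\geq\varepsilon\Big(1-\frac{H_{k-1}}{H_k}\Big)\geq\frac\varepsilon2\min\Big\{1,\log\frac{H_k}{H_{k-1}}\Big\}.$$
With \eqref{gap}, this gives $\min\{L,s_k-s_{k-1}\}\leq L(2u_k/\varepsilon+u_{k-1})$.

Consider the times $s$ in the life of $\sigma$ at which the triangle on the chosen side is about to be replaced by the next one in the list, within time $L$ and by a good flip. Summing over $k$, and allowing $L$ for each of the first and last flips, we see that these times have measure at most
\begin{equation}\label{budget}
L(2+3a_\sigma/\varepsilon).
\end{equation}

\vspace{1mm}
\emph{Summing over edges.} We must sum \eqref{budget} over both sides of the edges $\sigma$ which are alive at some $s\leq S$ and have $d_\sigma>s+L'$. Each of them is alive at a multiple of $L'$ in $[0,S+L']$, so there are at most $E(S/L'+2)$ of them.

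Let $a\geq\log(1/\varepsilon_0)$ exceed $a_\sigma$ for all initial edges and all $t\in J$. For a non-initial edge, $(a_\sigma-a)^+$ is the length of the set of $s\geq b_\sigma$ such that $r_\sigma\leq e^{-a-s}$. Therefore
$$\sum_{b_\sigma\leq S}(a_\sigma-a)^+\leq\int_0^Sn_{e^{-a}}(t,s)\,ds+\int_0^\infty n_{e^{-a-u}}(t,S)\,du .$$
By Lemma \ref{steep}, the integral of the right-hand side over $N$ is at most $Ce^{-a}(S+1)$. Writing $a_\sigma\leq a+(a_\sigma-a)^+$, we obtain
$$\dens(\mathcal Q_{L,L'})\leq C\varepsilon e^L+\frac{CL}{\varepsilon}\Big(\frac{1+a}{L'}+e^{-a}\Big).$$
It remains to choose $\varepsilon$ small, then $a$ large, then $L'$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{recurrence}]
Let $\eta>0$. By Lemmas \ref{onedies} and \ref{spread}, there are $L_1<\dots<L_E=L$ such that the union of $\mathcal P_{L_1}$ and the sets $\mathcal Q_{L_i,L_{i+1}}$ has density at most $\eta$. Outside this union, at least $i$ edges of $T(s)$ die by time $s+L_i$. This follows by induction on $i$, because $\Sigma$ is connected. So all of them die by time $s+L$.

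Take $\varepsilon\leq\varepsilon_0$ with $C\varepsilon\leq\eta$. Outside a set of density at most $3\eta$, all the edges of $T(s-L)$ die by time $s$, all those of $T(s)$ die by time $s+L$, and $n_\varepsilon(t,s+L)=0$. In that case an edge alive at some time in $[s,s+L]$ has $b_\sigma>s-L$ and $\varepsilon e^{-s-L}<r_\sigma<e^{L-s}$. So $s$ satisfies Definition \ref{defrec} with $K=2L+\log(1/\varepsilon)$.

If $t\in N$ is not recurrent, then $(t,s)$ is in the exceptional set for all large $s$. By Fatou's lemma, such $t$ have measure at most $3\eta$. As $\eta$ and $J$ are arbitrary, the proposition follows.
\end{proof}

\subsection{Recurrent directions}

\begin{lemma}\label{minimal}
A recurrent direction is minimal.
\end{lemma}

\begin{proof}
We first show that from every horizontal segment $\alpha$, some upward leaf meets $V$. Suppose not. We may assume that $\alpha$ lies in a triangle of $T_0$. All the leaves from $\alpha$ cross the same triangles of $T_0$, so by Lemma \ref{complete} they sweep out an immersed half-strip of infinite height.

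Take $p$ in the middle third of $\alpha$, on no edge of any $T(s)$. The triangle of $T(s)$ containing $p$ has width at least $|\alpha|/3$, since otherwise the segment from $p$ to its highest vertex would lie in the half-strip. But this width is non-increasing in $s$. A flip decreases it by the width of a side of the quadrilateral, so it is multiplied by at most $1-e^{-K}$ in each interval $[s,s+L]$ of Definition \ref{defrec}. This is a contradiction. The same holds for downward leaves. In particular there is no closed leaf.

Only finitely many leaves from $\alpha$ meet $V$ or an end of $\alpha$ before returning to its interior. On each complementary interval either all leaves return or none does, and we have just excluded the second case. So the return map and its inverse are defined outside finite sets. The union of the closed flow boxes is then a compact invariant set, bounded by closed leaves and saddle connections. There are none, so it is all of $\Sigma$. Hence every infinite half-leaf meets $\alpha$.
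\end{proof}

The next lemma uses boundary values of holomorphic functions on the $\mathrm{SL}(2,\R)$-orbit, in the spirit of Forni's use of Fatou's theorem in \cite{Forni}.

\begin{lemma}\label{survives}
If $\Sigma$ is strict, then for almost every recurrent $t$ all limit surfaces are strict.
\end{lemma}

\begin{proof}
The holonomy around a marked point passes to the limit, so we may assume that it is trivial at every marked point. Then $c=\log\rho$ is a non-zero class in $H^1(\Sigma,\R)$. Choose a symplectic basis $(\alpha_k,\beta_k)$ of homology with $c(\alpha_1)\neq0$.

For $\xi$ in the upper half-plane, the coordinates $X+\xi Y$ make $\Sigma$ a compact Riemann surface, which is that of $\Sigma_{t,y}$ when $\xi=-t+iy$. Its Beltrami coefficient is holomorphic in $\xi$, hence so is its period matrix \cite{Ahlfors}. Let $\eta_\xi$ be the holomorphic $1$-form with $\alpha_k$-periods $c(\alpha_k)$. By the bilinear relations,
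$$G(\xi)=\int_\Sigma c\wedge\eta_\xi\quad\text{is holomorphic, and}\quad \Im G(\xi)=\frac i2\int_\Sigma\eta_\xi\wedge\overline{\eta_\xi}>0.$$
Let $\|c\|_\xi$ be the least $L^2$ norm of a closed form representing $c$. The Cauchy-Schwarz inequality gives $|G|^2\leq C\|c\|_\xi^2\Im G$, and so $|G|\leq C\|c\|^2_\xi$. Now $-1/G$ maps the upper half-plane to itself, so by Fatou's theorem it has finite vertical limits almost everywhere. Hence $\liminf_{y\to0}\|c\|_{-t+iy}>0$ for almost every $t$.

Suppose that $\Sigma_{t,y_n}$ converges to a limit surface $\Sigma_\infty$. The piecewise affine maps $\Sigma_{t,y_n}\to\Sigma_\infty$ are uniformly quasiconformal. They carry $c$ to classes converging to the logarithm of the holonomy of $\Sigma_\infty$. If $\Sigma_\infty$ were a translation surface, $\|c\|_{-t+iy_n}$ would tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{each}, (1) and (2)]
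Lemma \ref{existence}, applied to the rotations of $\Sigma$, shows that every direction lies in an interval $I$ as above. Part (1) follows from Proposition \ref{recurrence} and Lemmas \ref{terminating} and \ref{minimal}.

For (2) we use the density point argument of \cite{Ghazouani}. Suppose that the set of recurrent directions in some $I$ has positive measure. Take a density point $t$ of this set with a strict limit surface $\Sigma_\infty=\lim\Sigma_{t,y_n}$. If $\Sigma_\infty$ had a hyperbolic closed geodesic, there would be $t_1<t_2$ such that, for large $n$, all directions in $[t_1,t_2]$ have a closed leaf on $\Sigma_{t,y_n}$. On $\Sigma$ these are the directions in $[t+y_nt_1,t+y_nt_2]$. They are not recurrent by Lemma \ref{minimal}, which contradicts the choice of $t$.
\end{proof}

\section{Proof of the main theorem}\label{main}

We now prove Theorem \ref{horizontal}. Let $T$ be a triangulation which is veering for $t=0$. Let $Z_T^+\subset Z$ be the cone of cocycles which are positive on its edges, oriented from left to right. For \emph{every} $X'\in Z_T^+$, the pair $(X',Y)$ defines a surface on which $T$ is veering, of the same type. The direction $t$ on this surface is the vertical direction on $(X'-tY,Y)$. We call $X'$ terminating or recurrent if the vertical direction on $(X',Y)$ is.

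\subsection{Finding one Morse-Smale deformation}

\begin{lemma}\label{hole}
If $\Sigma$ is strict, then $Z_T^+$ contains a terminating cocycle.
\end{lemma}

\begin{proof}
Suppose not. By Proposition \ref{recurrence} and Lemma \ref{minimal}, almost every direction close to the vertical is minimal on each surface $(X',Y)$ with $X'\in Z_T^+$. So none of these surfaces has a vertical hyperbolic closed geodesic.

By Theorem \ref{bgt}, after replacing $X$ by some $X-t_1Y$, we may assume that $\Sigma$ has a vertical closed geodesic $\gamma$. It is flat, so we can identify it with $\R/\Z$. Take a minimal direction $t\neq0$ in $I$, and let $g$ be its first return map to $\gamma$. The surface is the union of the flow boxes of $g$, glued along $\gamma$ and along pieces of separatrices with one end on $\gamma$. If all the slopes of $g$ were $1$, these gluings would all be translations. So some branch of $g$ has slope different from $1$.

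Cut along $\gamma$ and insert a flat cylinder of width $u\geq0$. This leaves $Y$ and the holonomy unchanged. It replaces $X$ by $X+uX_\gamma$, where $X_\gamma$ counts the crossings of each edge with $\gamma$, weighted by the positive factors which compare the charts. Since $X_\gamma\geq0$ on the edges, no triangle degenerates as $u$ grows. So the new surface is $(X+uX_\gamma,Y)$, and $X+uX_\gamma-tY\in Z_T^+$ for all $u\geq0$.

The return map in direction $t$ is now $g+u/t$ modulo $1$. For a suitable $u$, the branch chosen above has a fixed point in its interior. This gives a vertical hyperbolic closed geodesic on $(X+uX_\gamma-tY,Y)$, a contradiction.
\end{proof}

\subsection{A Borel-Cantelli argument}

\begin{proof}[Proof of Theorem \ref{horizontal}]
By Lemma \ref{existence} and Section \ref{deformations}, we may assume that $\Sigma$ has a veering triangulation $T_0$. We show that almost every $X'\in Z_{T_0}^+$ is terminating. Apply Proposition \ref{recurrence} and Lemma \ref{survives} on each line parallel to $Y$. By Fubini's theorem, almost every $X'$ is either terminating, or recurrent with a strict limit surface. We must show that the second case has measure zero.

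Let $\ell$ be the sum of the widths of the edges of $T_0$, a linear form on $Z$. For a cone $\mathcal K\subset Z_{T_0}^+$, put $\nu(\mathcal K)=\Leb(\mathcal K\cap\{\ell\leq1\})$. This measure is finite. Consider the triangulations $T$, with oriented edges and up to isotopy, which arise from $T_0$ by flips for some $X'$. The width of a flipped edge is the sum of the widths of two surviving edges. Hence $Z_T^+\subset Z_{T_0}^+$, every cocycle in $Z_T^+$ leads to $T$ by the same flips, and $\ell$ is a non-negative combination of the widths of the edges of $T$.

Let $p$ be the track of a strict surface with a veering triangulation. Lemma \ref{hole} gives a terminating track $p'$ with the same type and holonomy. Let $\mathcal U'$ be a relatively compact neighbourhood of $p'$ whose elements all terminate within $n_0$ flips. Let $\mathcal U$ be a small neighbourhood of $p$. For each $T$ as above, together with an identification of its type with that of $p$, let $\mathcal A_T$ and $\mathcal H_T$ be the sets of $X'\in Z_T^+$ for which the track of $T$ lies in $\mathcal U$ and $\mathcal U'$ respectively. We claim that
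\begin{equation}\label{compare}
\nu(\mathcal A_T)\leq C\,\nu(\mathcal H_T),\qquad\text{with $C$ independent of $T$.}
\end{equation}

Indeed, given $q\in\mathcal U$, scale the charts so that all triangles have width $1$. The gluing factors are then continuous in $q$. So is the corresponding space of cocycles $Z(q)\subset\R^{3F}$, because the holonomy of $p$ is non-trivial. If $\mathcal U$ is small, each $Z(q)$ therefore contains a ball of fixed radius and bounded centre, made of positive cocycles with track in $\mathcal U'$. Moreover, since $\Sigma$ is connected, a positive cocycle of $Z(q)$ with track in $\mathcal U\cup\mathcal U'$ has all its widths uniformly comparable to its norm.

If $\mathcal A_T$ is not empty, the track $q$ of one of its elements identifies $Z$ with $Z(q)$. Let $|\ell|$ be the sum of the coefficients of $\ell$ as a non-negative combination of widths in $Z(q)$. On $\mathcal A_T\cup\mathcal H_T$, the form $\ell$ is comparable to $|\ell|$ times the norm. So, for the Euclidean volume of $Z(q)$, the set $\mathcal A_T\cap\{\ell\leq1\}$ has volume at most $C|\ell|^{-\dim Z}$, and $\mathcal H_T\cap\{\ell\leq1\}$ has volume at least $C^{-1}|\ell|^{-\dim Z}$. This proves \eqref{compare}.

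If $X'\in\mathcal H_T$, then $T$ is within $n_0$ flips of the terminal triangulation of $X'$, which is unique. So each $X'$ lies in a bounded number of the sets $\mathcal H_T$. Hence $\sum_T\nu(\mathcal H_T)<\infty$, and by \eqref{compare} almost every $X'$ lies in only finitely many $\mathcal A_T$. But a recurrent $X'$ having a limit surface with track in $\mathcal U$ lies in infinitely many. Countably many sets $\mathcal U$ cover the tracks of all strict surfaces, and the theorem follows.
\end{proof}

\section{Affine interval exchange transformations}\label{exchanges}

Let $\pi$ be a permutation of $\{1,\dots,d\}$, and let $0=u_0<\dots<u_d=1$ and $0=v_0<\dots<v_d=1$. The associated affine interval exchange $f$ maps $I_j=(u_{j-1},u_j)$ onto $(v_{\pi(j)-1},v_{\pi(j)})$ by an affine map $f_j$ of slope $\lambda_j=e^{\omega_j}$. We use Lebesgue measure on the $2d-2$ parameters $(u,v)$. Away from $\omega=0$, the map $(u,v)\mapsto\omega\in\R^d$ is a submersion with fibres of dimension $d-2$.

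We say that $f$ is Morse-Smale if it has finitely many periodic orbits, all hyperbolic, and every infinite forward or backward orbit converges to one of them. The point $0$ counts as a fixed point if $\pi(1)=1$, and so does $1$ if $\pi(d)=d$.

To apply Theorem \ref{horizontal} we need a suspension of $f$ whose deformations do not create additional intervals. Such a suspension need not exist, and we begin by identifying the obstruction. Until the end of the section we assume that $\pi(1)\neq1$ and $\pi(d)\neq d$, unless stated otherwise.

\subsection{Suspensions}
We adapt Veech's zippered rectangles \cite{Veech}. A \emph{suspension datum} consists of a continuous function $b$ on $[0,1]$ and of real numbers $\gamma_j,P_k,Q_l$, with $b(0)=b(1)=P_0=P_d=Q_0=Q_d=0$, such that
\begin{equation}\label{equalities}
\gamma_j=P_{j-1}-Q_{\pi(j)-1}/\lambda_j=P_j-Q_{\pi(j)}/\lambda_j\qquad(1\leq j\leq d)
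\end{equation}
and, for $1\leq j\leq d$ and $0<k,l<d$,
\begin{equation}\label{inequalities}
h_j:=\frac{b\circ f_j}{\lambda_j}+\gamma_j-b>0\ \text{ on }\overline{I_j},\qquad P_k-b(u_k)>0,\qquad b(v_l)-Q_l>0 .
\end{equation}
The inequalities are open conditions, so $b$ may be taken piecewise affine.

Given such a datum, let $R_j$ be the region between the graphs of $b$ and $b+h_j$ over $\overline{I_j}$. Glue its top to the graph of $b$ by the dilation $(X,Y)\mapsto(f_j(X),\lambda_j(Y-\gamma_j))$. The points $(u_{j-1},P_{j-1})$ and $(u_j,P_j)$ cut the vertical sides of $R_j$ into lower and upper parts. Glue the lower parts of adjacent regions by the identity. By \eqref{equalities}, the dilations above map the upper parts, two by two, onto the segments $\{v_l\}\times[Q_l,b(v_l)]$. Glue them accordingly. The result is a dilation surface on which $f$ is the first return map of the vertical foliation to the graph of $b$.

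The next lemma is a duality argument of the kind used by Sullivan \cite{Sullivan}.

\begin{lemma}\label{duality}
If $f$ has no suspension datum, it preserves a signed measure $\varphi(x)\,dx$, where $\varphi$ is bounded, non-decreasing and non-constant.
\end{lemma}

\begin{proof}
The quantities in \eqref{inequalities} depend linearly on $(b,\gamma,P,Q)$. By the Hahn-Banach theorem there are measures $m_j\geq0$ on $\overline{I_j}$ and numbers $\alpha_k,\beta_l\geq0$, not all zero, such that
$$\Lambda=\sum_j\int h_j\,dm_j+\sum_k\alpha_k\big(P_k-b(u_k)\big)+\sum_l\beta_l\big(b(v_l)-Q_l\big)$$
vanishes whenever \eqref{equalities} holds. So for some numbers $\varphi_j^\pm$ we have identically
$$\Lambda=\sum_j\varphi_j^+\Big(\gamma_j-P_j+\frac{Q_{\pi(j)}}{\lambda_j}\Big)-\sum_j\varphi_j^-\Big(\gamma_j-P_{j-1}+\frac{Q_{\pi(j)-1}}{\lambda_j}\Big).$$
Comparing the coefficients of $\gamma_j$, $P_k$ and $Q_l$ gives
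$$m_j(\overline{I_j})=\varphi_j^+-\varphi_j^-,\qquad\alpha_k=\varphi_{k+1}^--\varphi_k^+,\qquad\beta_l=\frac{\varphi_{i'}^-}{\lambda_{i'}}-\frac{\varphi_i^+}{\lambda_i},$$
where $\pi(i)=l$ and $\pi(i')=l+1$.

Put $\varphi(x)=\varphi_j^-+m_j([u_{j-1},x])$ on $I_j$. Let $\tilde\varphi$ be the density of $f_*(\varphi\,dx)$, so that $\tilde\varphi\circ f_j=\varphi/\lambda_j$. The relations above show that, on $(0,1)$,
$$d\varphi=\sum_jm_j+\sum_k\alpha_k\delta_{u_k},\qquad d\tilde\varphi=\sum_j\frac{(f_j)_*m_j}{\lambda_j}+\sum_l\beta_l\delta_{v_l}.$$
These two measures are equal, because $\Lambda$ does not depend on $b$. Since $\varphi$ and $\tilde\varphi$ also have the same integral, they coincide.

If $\varphi$ were constant, the $\alpha_k$ and $\beta_l$ would vanish, and both $m_j$ and $(f_j)_*m_j$ would be carried by $\{0,1\}$. As $f_1(0)$ and $f_d(1)$ lie in $(0,1)$, all the $m_j$ would vanish too.
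\end{proof}

\begin{lemma}\label{suspendable}
If $d\geq3$, almost every $f$ has a suspension datum.
\end{lemma}

\begin{proof}
A \emph{connection} is a relation $f^n(v_l)=u_k$ with $n\geq0$ and $0<k,l<d$. For fixed $u$ and a fixed itinerary, the left-hand side is a polynomial of degree exactly $n+1$ in $v$. So almost every $f$ has no connection, and no slope equal to $1$. Take such an $f$, and suppose that it preserves $\varphi\,dx$ as in Lemma \ref{duality}.

The intervals $\{\varphi>0\}$ and $\{\varphi<0\}$ are invariant. Suppose that one of them is non-empty and has an end $x_0\in(0,1)$. As there is no connection, $f$ or $f^{-1}$ is affine near $x_0$, and it must fix $x_0$. A hyperbolic fixed point is incompatible with a finite invariant measure having positive density on one side of it. So $\varphi$ does not vanish on $(0,1)$ and has constant sign. The primitive of $|\varphi|$ conjugates $f$ to a standard interval exchange without connection. By Keane's theorem \cite{Keane}, $f$ is minimal.

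The function $\psi=\log|\varphi|$ is monotone and non-constant, and $\psi\circ f_j=\psi-\omega_j$. It is bounded, because $f_1(0)$ and $f_d(1)$ are interior points. It is continuous, because a jump would be repeated along an infinite half-orbit. So $|d\psi|$ is a finite non-atomic invariant measure, which has full support by minimality. Hence $\pm\psi$ conjugates $f$ to a standard interval exchange with permutation $\pi$ and translation vector $\mp\omega$.

The translation vector of a standard interval exchange is a linear function $\Omega_\pi$ of its lengths. If $\Omega_\pi$ is singular, $\omega$ lies in a fixed hyperplane. Otherwise $\omega$ determines the lengths. Almost every interval exchange with a given irreducible permutation is uniquely ergodic \cite{Masur,Veech}. So outside a null set of $\omega$, the measures $|\varphi|\,dx$ and $|d\psi|$ are proportional. Then $dx$ is proportional to $e^{-\psi}|d\psi|$, and at most two maps $f$ correspond to $\omega$. As $d-2\geq1$, we obtain a null set of parameters in both cases.
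\end{proof}

\subsection{Proof of Theorem \ref{aiet}}
Let $f$ have a suspension datum, with $\omega\neq0$. Let $\Sigma$ be the associated surface, which is strict. Mark the corners of the graph of $b$, and enough further points to triangulate $\Sigma$.

In a small horizontal deformation $X'$, the graph of $b$ persists as a chain of saddle connections. The return map to it has the same permutation and slopes as $f$, and its lengths are linear in $X'$ up to normalisation. Every map close to $f$ with these slopes arises in this way, because the same $(b,\gamma,P,Q)$ is a suspension datum for it. So Theorem \ref{horizontal} shows that almost every map close to $f$ with the same slopes is Morse-Smale. By Lemma \ref{suspendable} and Fubini's theorem, Theorem \ref{aiet} holds when $\pi(1)\neq1$ and $\pi(d)\neq d$.

Suppose now that $\pi(1)=1$ and $\lambda_1\neq1$. Extend $f_1$ affinely a little to the left of $0$, add two exchanged intervals further to the left, and rescale. This gives an affine interval exchange $\hat f$ on $d+2$ intervals, whose permutation does not fix $1$. Every map close to $\hat f$ has a hyperbolic fixed point in its third interval, and its restriction to the right of that point has permutation $\pi$. This restriction map preserves the Morse-Smale property. It has a smooth section through $\hat f$, so it is a submersion near $\hat f$. We proceed in the same way at the right end if $\pi(d)=d$. The theorem for $\pi$ thus follows from the case already treated. \qed

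\section{Dilation tori and circle homeomorphisms}\label{tori}

Part (3) of Theorem \ref{each} follows from part (2) and the next proposition. The function $\tau$ in its proof is a version of Arnold's complex rotation number, see \cite{BuffGoncharuk}.

\begin{proposition}
A dilation torus with no hyperbolic closed geodesic is a translation torus.
\end{proposition}

\begin{proof}
All cone angles are $2\pi$, so leaves can be continued through marked points. Consider a closed leaf in this extended sense. On each side of it the return map is linear. It must be the identity, since otherwise nearby directions would have hyperbolic closed geodesics. So the leaf is bordered by flat cylinders. Their far boundaries are again closed leaves, and continuing in this way we fill the torus with finitely many flat cylinders.

By Theorem \ref{bgt}, we may assume that this happens in the horizontal direction. Then $\Sigma$ is a cyclic stack of cylinders $\R/\Z\times[0,m_i]$ glued by piecewise affine homeomorphisms. The return map of the direction $t$ to a horizontal circle is a circle homeomorphism. If it has a periodic point, it is periodic by the first paragraph. So in all cases it preserves a non-atomic probability measure. Integrating this measure gives a continuous multivalued function $\Phi_t$ on $\Sigma$, constant along the leaves, with period $1$ along horizontal circles.

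Write the Riemann surface with coordinates $X+\xi Y$ as $\C/(\Z+\tau(\xi)\Z)$, where horizontal circles correspond to the period $1$. The function $\tau$ is holomorphic. By the Cauchy-Schwarz inequality, a closed $1$-form with horizontal period $1$ has squared $L^2$ norm at least $\Im\tau$.

Let $0<y\leq1$. The cylinders of $\Sigma_{t,y}$ have circumference $1$ and heights $m_iy$, and the gluing maps are bi-Lipschitz uniformly in $t$ and $y$. Take a partition of unity $(\chi_k)$ on $\Sigma_{t,y}$ whose supports have diameter $O(y)$ and bounded overlap, with $|d\chi_k|=O(1/y)$. Let $p_k$ be a point in the support of $\chi_k$, and let $o_k$ be the oscillation of $\Phi_t$ on this support. Then $\sum o_k\leq C$. The function $\tilde\Phi=\sum\Phi_t(p_k)\chi_k$, defined on the universal cover, has the same periods as $\Phi_t$. Since $d\tilde\Phi=\sum(\Phi_t(p_k)-\Phi_t)\,d\chi_k$, we get
$$\Im\tau(-t+iy)\leq\int|d\tilde\Phi|^2\leq C\sum_ko_k^2\leq C'\max_ko_k .$$
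So the positive harmonic function $\Im\tau$ is bounded for $\Im\xi\leq1$, and tends to $0$ along every vertical line as $\Im\xi\to0$. By the Herglotz representation, $\tau(\xi)=M\xi+M'$ with $M>0$ and $M'$ real.

The identity of $\Sigma$, from the structure $\xi=i$ to the structure $\xi=2i$, has dilatation $2$. So has the vertical stretch from $\C/(\Z+\tau(i)\Z)$ to $\C/(\Z+\tau(2i)\Z)$, which is homotopic to it. Affine maps are the only extremal quasiconformal maps between tori, so the two maps agree up to a translation. Let $\eta$ be the normalised holomorphic $1$-form for $\xi=i$. Equality of the Beltrami coefficients reads $d\bar z/dz=\bar\eta/\eta$. Thus $\eta/dz$ is real and holomorphic, hence constant in each chart. The primitives of $\eta$ form a translation atlas for $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
Glue the top of $\R/\Z\times[0,1]$ to its bottom by $f$. This dilation torus is strict, since $f$ is not a rotation. The return map in direction $t$ is $x\mapsto f(x+t)$, which is conjugate to $f+t$ by a rotation. Theorem \ref{each}(3) concludes.
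\end{proof}

\section{Further comments/open questions}

\paragraph*{\bf Particular surfaces}
We have not proved that Morse-Smale directions have full measure on every strict surface of genus at least two. Theorem \ref{surfaces} gives this for almost every surface in each strict isoholonomic leaf. By Theorem \ref{each}(2), in each genus the statement for all strict surfaces is equivalent to a positive answer to the following question from \cite{DFG,Ghazouani,BGT}.

\begin{question}
Must a dilation surface whose closed geodesics are all flat be a translation surface?
\end{question}

\noindent Lemma \ref{hole} avoids this question by deforming the surface, which cannot be done inside a single $\mathrm{SL}(2,\R)$-orbit.

\vspace{3mm}

\paragraph*{\bf Hausdorff dimension}
Lemma \ref{survives} gives no rate, and we have not made Proposition \ref{recurrence} quantitative. So our argument does not bound the dimension of the exceptional set.

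\begin{question}
For $d\geq3$, do the affine interval exchanges which are not Morse-Smale form a set of Hausdorff dimension less than $2d-2$?
\end{question}

\end{document}
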